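\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsfonts,amssymb,mathtools,bm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Mm}{\mathbf{M}}
\newcommand{\Irr}{\mathbf{I}}
\newcommand{\Bp}{\mathbf{B}_+}
\newcommand{\NE}{\overline{NE}}
\newcommand{\ld}{\operatorname{ld}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\Res}{\operatorname{Res}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
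\newtheorem{ex}[thm]{Example}
\newtheorem{setup}[thm]{Set-up}
\newtheorem{cons}[thm]{Construction}

\begin{document}

\title{Minimal models of corank one foliations of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, in every dimension, that a corank one foliation of general type with simple singularities on a projective manifold has a minimal model. The same holds for lc non-dicritical foliations on $\Qq$-factorial klt varieties, and with a boundary. When the canonical class is only pseudo-effective, we construct a minimal model program in which all but finitely many steps are flips of the ambient variety. This gives minimal models of such foliations on fourfolds and on varieties of general type, and it reduces the remaining case to the termination of klt flips.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are defined over $\mathbb C$.

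\medskip

\noindent\textbf{Minimal models of varieties.} The minimal model program (MMP) has two outcomes. A projective manifold whose canonical class is not pseudo-effective is birational to a Mori fiber space. Otherwise one looks for a minimal model, that is, a model on which the canonical class is nef. Birkar, Cascini, Hacon and M\textsuperscript{c}Kernan \cite{BCHM10} constructed Mori fiber spaces, and minimal models of varieties of general type. The existence of minimal models without the general type assumption was obtained recently in \cite{Ope26a}.

\medskip

\noindent\textbf{Minimal models of foliations.} The same alternative is expected for a foliation $\Ff$ with mild singularities, with $K_\Ff$ in place of $K_X$. The program has been carried out on surfaces \cite{McQ08,Bru15} and on threefolds \cite{Spi20,CS21,SS22,CS20}. In higher dimension most of the work concerns algebraically integrable foliations \cite{CHLX23,LMX25}. For these, Chen, Liu and Wang \cite{CLW25} showed that the different Mori fiber spaces are connected by Sarkisov links.

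This paper is about the other outcome, for foliations whose leaves need not be algebraic. Whether a foliation with pseudo-effective canonical class has a minimal model is one of the two central questions in the survey \cite{CS26a}. The closest earlier result is due to Cascini and Spicer \cite{CS26b}, who proved that \emph{smooth} corank one foliations of general type have minimal models. Smooth foliations are rare: there is none of corank one on $\mathbb P^n$ for $n\geq 2$, and blow-ups cannot in general remove the singularities of a foliation. The natural starting point for the MMP is a foliation with \emph{simple} singularities. Every corank one foliation has such a model in dimension at most three \cite{Can04}, and this is expected in all dimensions.

Our first result is the existence of minimal models in this setting.

\begin{thm}\label{thm: simple}
Let $\Ff$ be a corank one foliation with simple singularities on a smooth projective variety $X$ of any dimension. If $K_\Ff$ is big, then $\Ff$ has a minimal model. More precisely, there is a finite sequence of $K_\Ff$-divisorial contractions and flips $(X,\Ff)\dashrightarrow (X',\Ff')$ such that $X'$ is projective, $\Qq$-factorial and klt, and $K_{\Ff'}$ is nef.
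\end{thm}

We work in a larger class, which is stable under the MMP. Call a triple $(X,\Ff,B)$ \emph{admissible} if $(X,B)$ is a projective $\Qq$-factorial klt pair with rational boundary, $\Ff$ is a non-dicritical foliation of corank one (Definition \ref{defn: nd}), and $(\Ff,B)$ is lc.

\begin{thm}\label{thm: reduction}
Let $(X,\Ff,B)$ be an admissible triple such that $K_\Ff+B$ is pseudo-effective. For almost every ample class $A\in N^1(X)_\Rr$ such that $K_\Ff+B+A$ is ample, the $(K_\Ff+B)$-MMP with scaling of $A$ exists and consists of admissible triples. All but finitely many of its steps are $(K_X+B)$-flips.

In particular, if klt flips terminate in dimension $\dim X$, then $(X,\Ff,B)$ has a minimal model.
\end{thm}

\begin{thm}\label{thm: termination}
The MMP of Theorem \ref{thm: reduction} terminates with a minimal model in each of the following cases.
\begin{enumerate}
\item $tK_\Ff+(1-t)K_X+B$ is big for some real number $t$. This holds if one of $K_\Ff+B$, $K_X+B$ and $-(K_X+B)$ is big.
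\item $\dim X\leq 4$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor: zariski}
In either case of Theorem \ref{thm: termination}, the pullback of $K_\Ff+B$ to some resolution of $X$ has a Zariski decomposition with rational coefficients. In particular, $\vol(K_\Ff+B)$ is rational.
\end{cor}

The proofs use the existence of minimal models of generalized pairs in dimension $\dim X-1$ (Theorem \ref{thm: gpair}). For $\dim X\geq 6$ this rests on the preprint \cite{Ope26a}, and Theorem \ref{thm: termination}(2) uses the preprint \cite{Ope26b}. We do not prove termination when $\dim X\geq 5$ and none of the divisors in Theorem \ref{thm: termination}(1) is big.

Let us describe what the singularities change and how we deal with them. For a smooth foliation, the Bott connection makes every $K_\Ff$-flip a $K_X$-flip \cite{CS26b}. For a singular foliation, a $K_\Ff$-flip can be $K_X$-positive. Nor can one follow \cite{BCHM10}, because the canonical ring of a foliated surface of general type need not be finitely generated \cite{McQ08}. Put $N=K_\Ff-K_X$. The proof has three parts.

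First, we show that the locus of a $K_\Ff$-negative ray on which $N$ is non-zero is tangent to $\Ff$. Over such a locus the $1$-form defining $\Ff$ has a non-zero residue along every divisor. Together with the orthogonality estimate of \cite{BDPP13}, these residues produce a klt boundary whose class is close to $N$ plus an ample divisor. This constructs the flips, and it extracts lc places of $\Ff$. No resolution of $\Ff$ is needed.

Second, we prove special termination near the singular locus of $\Ff$. Here foliated adjunction \cite{CS25} does not preserve log canonicity: for the saddle-node $x^{k+1}dy-y\,dx$, the different on $\{y=0\}$ has coefficient $k+1$. The excess $k$ is the irregularity of the Bott connection. We show that the irregularity is a nef $\mathbf b$-divisor which does not change along the MMP, and that adjunction gives an lc \emph{generalized} pair with this nef part.

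Third, Kawamata--Viehweg vanishing shows that $N$ is trivial on every flip which avoids the codimension two singularities of $\Ff$. The remaining flips are therefore $K_X$-flips, and we bound their number with the local volume estimate of Han, Qi and Zhuang \cite{HQZ25}.

\section{Preliminaries}

Our terminology for the MMP is that of \cite{KM98,BCHM10}. For foliations we follow \cite{CS21}, and for generalized pairs \cite{BZ16,HL22}. Prime divisors over $X$ include those on $X$. We write $\sigma_E$ for the asymptotic order of vanishing of \cite{Nak04}, and $\Bp$ for the augmented base locus.

\subsection{Foliations of corank one}

Let $X$ be a normal variety of dimension $n$, and let $\Ff$ be the corank one foliation defined by a rational $1$-form $\omega$ with $\omega\wedge d\omega=0$. We put
$$N:=-\dv(\omega),\qquad\text{so that}\qquad K_\Ff=K_X+N.$$
For a prime divisor $E$ over $X$, we set $\epsilon(E)=0$ if $E$ is invariant and $\epsilon(E)=1$ otherwise.

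Let $y$ be a uniformizer at the generic point of $E$. The \emph{logarithmic order} $\ell_E(\alpha)$ of a rational $1$-form $\alpha$ is the largest $k$ such that $y^{-k}\alpha$ is a section of $\Omega^1(\log E)$ at that point; we put $\ell_E(0)=+\infty$. Writing $\omega$ in a basis $dy/y,dz_2,\dots,dz_n$ gives the following two facts.
\begin{itemize}
\item[(L1)] $E$ is invariant if and only if $y^{-\ell_E(\omega)}\omega$ has non-zero residue along $E$. The order of vanishing of $\omega$ along $E$ is $\ell_E(\omega)-1+\epsilon(E)$.
\item[(L2)] Let $X'\dashrightarrow X$ be dominant, and let $E'$ be a divisor over $X'$ such that $\ord_{E'}$ restricts to $e\cdot\ord_E$ with $e>0$. Then $\ell_{E'}(\alpha)=e\,\ell_E(\alpha)$ and $\epsilon(E')=\epsilon(E)$.
\end{itemize}

Now let $X$ be $\Qq$-factorial. We define
$$o(E):=\ell_E(\omega)+\ord_E(N).$$
This number depends on $X$, but not on the choice of $\omega$. By (L1), the log discrepancies $\ld(E,X,B):=a(E,X,B)+1$ and $\ld(E,\Ff,B):=a(E,\Ff,B)+\epsilon(E)$ satisfy
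\begin{equation}\label{eq: ld}
\ld(E,\Ff,B)=\ld(E,X,B)-o(E).
\end{equation}
The pair $(\Ff,B)$ is \emph{lc} if these numbers are all non-negative. An \emph{lc place} of $(\Ff,B)$ will mean an exceptional divisor $E$ with $\ld(E,\Ff,B)=0$.

Let $\pi\colon W\to X$ be a resolution, let $D$ be a reduced snc divisor containing the exceptional locus, and put $O_D:=\sum_{E\subset D}o(E)E$. By the definition of $o(E)$, the divisor $\pi^*N-O_D$ is integral and
\begin{equation}\label{eq: logform}
\omega\in H^0\big(W,\Omega^1_W(\log D)\otimes\Oo_W(\pi^*N-O_D)\big).
\end{equation}
By (L1), this section has non-zero residue along every invariant component of $D$.

\subsection{Non-dicritical singularities}

On a klt variety, reflexive differential forms extend to regular forms on any resolution \cite{GKKP11}. They can also be pulled back, compatibly with composition, along any morphism from a smooth variety \cite{Keb13}. \'Etale locally at a point of codimension two, a klt variety is the quotient of a smooth variety by a finite group acting freely in codimension one (\cite[Proposition 9.3]{GKKP11} and Artin approximation). We call this smooth variety the \emph{local cover}.

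\begin{lem}\label{lem: tangent}
Let $X$ be $\Qq$-factorial and klt. Then $o(E)\geq 0$ for every $E$, and whether $o(E)>0$ depends only on the center $V$ of $E$. Call $V$ \emph{tangent} if $o(E)>0$, and \emph{transverse} otherwise. Then:
\begin{enumerate}
\item Every subvariety of a tangent subvariety is tangent.
\item If $V$ is transverse, then $E$ is not invariant, and the foliation induced on $E$ is the pullback of a corank one foliation on $V$.
\end{enumerate}
\end{lem}
\begin{proof}
Locally on $X$, let $X'\to X$ be the index one cover of $N$. It is klt, and the conormal sheaf of the induced foliation is generated by a reflexive form $\omega'$ on which the Galois group acts by a character. Let $E'$ be a divisor over $X'$ above $E$, and let $V'$ be its center. By (L2), $o(E)$ is a positive multiple of $\ell_{E'}(\omega')$.

Since $\omega'$ is regular along $E'$, we have $\ell_{E'}(\omega')\geq 0$. Equality holds if and only if $\omega'|_{E'}\neq 0$, and then $E'$ is not invariant. Moreover, $\omega'|_{E'}$ comes from the pullback $\omega'_{V'}$ of $\omega'$ to the smooth locus of $V'$. So $o(E)=0$ if and only if $\omega'_{V'}\neq0$, and in this case the kernel of $\omega'_{V'}$ descends to $V$. This proves everything except (1).

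If $\omega'_{V'}=0$, then $\omega'$ pulls back to zero on a resolution of $V'$. Every subvariety of $V'$ is dominated by a smooth variety mapping to this resolution, and (1) follows.
\end{proof}

\begin{defn}\label{defn: nd}
A corank one foliation on a $\Qq$-factorial klt variety is \emph{non-dicritical} if every divisor with tangent center is invariant. By Lemma \ref{lem: tangent}, this means that
\begin{equation}\label{eq: nd}
o(E)=0\ \text{ if $E$ is not invariant},\qquad o(E)>0\ \text{ if $E$ is invariant}.
\end{equation}
\end{defn}

\begin{ex}\label{ex: simple}
If $X$ is smooth and projective and $\Ff$ has simple singularities, then $(X,\Ff,0)$ is admissible. We recall why (cf.\ \cite[Section 2]{CS21}). Let $E$ have tangent center $V$. At a general point of $V$ there are formal coordinates such that $V\subset\{x_1=\dots=x_r=0\}$ and $\Ff$ is defined by $x_1\cdots x_r\,\omega_0$, where
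$$\omega_0=\sum_{i=1}^r\lambda_i\frac{dx_i}{x_i}\qquad\text{or}\qquad\omega_0=\sum_{i=1}^kp_i\frac{dx_i}{x_i}+\psi(x_1^{p_1}\cdots x_k^{p_k})\sum_{i=2}^r\lambda_i\frac{dx_i}{x_i}.$$
In the first case no non-trivial combination of the $\lambda_i$ with non-negative integer coefficients vanishes. In the second case the $p_i$ are positive integers and $\psi(0)=0$. Regular points are the case $r=1$. In all cases $\omega_0$ has non-zero residue along $E$. Hence $E$ is invariant and $o(E)=\sum_{i\le r}\ord_Ex_i\leq\ld(E,X,0)$.
\end{ex}

\subsection{Divisors over a divisor}

Let $E$ be a prime divisor over $X$ and $w$ a prime divisor over $E$. Choose a smooth model of $X$ on which $E$ is a smooth divisor and $w$ is a divisor of $E$. At the generic point of $w$ choose \'etale coordinates $x,y,z_3,\dots,z_n$ with $E=\{y=0\}$ and $w=\{x=y=0\}$. Let $E_{w,k}$ be the divisor given by the monomial valuation with weights $(1,k)$ in $(x,y)$. If $D$ is an $\Rr$-Cartier $\Rr$-divisor on a model of $X$ and $\ord_ED=0$, then
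\begin{equation}\label{eq: flag}
\ord_{E_{w,k}}D=\ord_w(D|_E)\qquad\text{for }k\gg0.
\end{equation}

\begin{lem}\label{lem: flag}
Assume that $\ell_E(\omega)=0$, and let $k\gg 0$.
\begin{enumerate}
\item If $E$ is not invariant, then $\ell_{E_{w,k}}(\omega)=\ell_w(\omega|_E)$. Moreover, $E_{w,k}$ is invariant if and only if $w$ is invariant for $\omega|_E$.
\item If $\omega=dy/y+\beta$ with $\beta$ regular at the generic point of $E$, then $\ell_{E_{w,k}}(\omega)=\min\{0,\ell_w(\beta|_E)\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $\omega=a\,dy/y+b\,dx/x+\sum c_j\,dz_j$. The forms $dy/y,dx/x,dz_j$ are also a basis of the logarithmic forms along $E_{w,k}$, where their residues are $k,1,0$. A coefficient which vanishes on $E$ has arbitrarily large order along $E_{w,k}$ for large $k$. Any other coefficient has the order of its restriction to $E$ along $w$. In (1) we have $a|_E=0$, and in (2) we have $a|_E=1$. Both claims follow, using (L1).
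\end{proof}

\subsection{Generalized pairs}

We use the following result in dimension at most $n-1$.

\begin{thm}[\cite{Ope26a,TX24}]\label{thm: gpair}
Let $(V,B,\Mm)$ be a projective NQC lc generalized pair such that $K_V+B+\Mm_V$ is pseudo-effective. Then some $(K_V+B+\Mm_V)$-MMP terminates with a minimal model.
\end{thm}

Indeed, by \cite{Ope26a} every projective lc pair with rational boundary and pseudo-effective log canonical divisor has a minimal model. This gives relative minimal models of smooth varieties: compactify, and add the pullback of a sufficiently ample divisor of the base. Then \cite[Theorems A and B]{TX24} give the statement above. For $\dim V\leq4$ it is \cite[Theorem A and Corollary E]{TX24}, and \cite{Ope26a} is not needed.

\begin{lem}\label{lem: affine}
In Theorem \ref{thm: gpair}, put $L:=K_V+B+\Mm_V$. Let $C\geq0$ be an $\Rr$-Cartier $\Rr$-divisor such that $(V,B+C,\Mm)$ is lc. Then there is $s_*>0$ such that $s\mapsto\sigma_w(L+sC)$ is affine on $[0,s_*]$ for every divisor $w$ over $V$.
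\end{lem}
\begin{proof}
We may assume that $(V,B,\Mm)$ is $\Qq$-factorial dlt. Run an $L$-MMP $V\dashrightarrow V'$ which ends with $L'$ nef. For small $s$ its steps are also $(L+sC)$-negative, so $(V',B'+sC',\Mm)$ is lc. For $0<s_*\ll1$, every $(L'+s_*C')$-MMP is $L'$-trivial, by the bound on the length of extremal rays \cite[Section 3]{HL22}. Choose one which terminates, say with $V''$. For all $s\in[0,s_*]$, the map $V\dashrightarrow V''$ is $(L+sC)$-non-positive and $L''+sC''$ is nef. So $\sigma_w(L+sC)$ is the order along $w$ of the difference of the pullbacks of $L+sC$ and $L''+sC''$. This is affine in $s$.
\end{proof}

\section{Existence of the minimal model program}

In this section $(X,\Ff,B)$ is an admissible triple of dimension $n\geq2$. We say that a nef $\Rr$-divisor $H$ \emph{cuts out} a ray $R$ if $H^\perp\cap\NE(X)=R$.

\subsection{Rays with transverse locus}

\begin{lem}\label{lem: transverse}
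Let $R$ be a $(K_\Ff+B)$-negative ray cut out by a nef and big $\Rr$-divisor $H$. If some component $V$ of $\Bp(H)$ is transverse, then $N\cdot R=0$.
\end{lem}
\begin{proof}
\noindent\textbf{Step 1.} We apply subadjunction to $V$.

Choose a $\Qq$-divisor $D$ with stable base locus $\Bp(H)$ such that $H-D$ is ample. Then $D\cdot R<0$. A suitable combination of general members of $|mD|$, for $m$ divisible enough, is a $\Qq$-divisor $\Delta\geq0$ with the following properties: $\Delta\cdot R<0$, the pair $(X,B+\Delta)$ is klt outside $\Bp(H)$, and it is lc but not klt at the generic point of $V$.

Let $\pi\colon Y\to X$ be a $\Qq$-factorial dlt modification (see \cite{FH23}), and write $K_Y+\Delta_Y=\pi^*(K_X+B+\Delta)$. Thus every exceptional divisor has coefficient at least one in $\Delta_Y$, and truncating the coefficients at one gives a dlt pair. Some component $S$ of $\Delta_Y$ has coefficient one and center $V$. Write $(K_Y+\Delta_Y)|_S=K_S+\Delta_S$, so that $\Delta_S\geq0$. Let $f\colon S\to V'$ be the contraction in the Stein factorization of $S\to V$. The canonical bundle formula \cite[Theorem 3.6]{FG14} gives
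\begin{equation}\label{eq: cbf}
(K_X+B+\Delta)|_{V'}\sim_\Qq K_{V'}+\sum_w(1-c_w)w+M.
\end{equation}
Here $w$ runs over the prime divisors of $V'$, the number $c_w\leq1$ is the lc threshold of $f^*w$ for $(S,\Delta_S)$ over the generic point of $w$, and $M$ is the pushforward of a nef divisor.

\medskip

\noindent\textbf{Step 2.} We restrict $\omega$ to $V'$.

As $V$ is transverse, $S$ is not invariant and $o(S)=0$. By Lemma \ref{lem: tangent}(2), we may rescale $\omega$ so that $\ell_S(\omega)=0$ and $\omega|_S=f^*\omega'$, where $\omega'$ defines a corank one foliation $\Ff'$ on $V'$. Then $\ord_SN=0$, so the divisor $N_S:=\pi^*N|_S$ is defined. For a divisor $v$ over $S$ put $o(v):=\ell_v(f^*\omega')+\ord_vN_S$. By \eqref{eq: flag} and Lemma \ref{lem: flag}(1), we have $o(v)=o(S_{v,k})$ and $\epsilon(v)=\epsilon(S_{v,k})$ for $k\gg0$. So \eqref{eq: nd} holds for divisors over $S$.

A divisor $v\subset S$ which dominates $V'$ is not invariant and has $\ell_v(f^*\omega')=0$. Hence $N_S$ is vertical. It is also $\Qq$-linearly equivalent to a pullback, so $N_S=f^*N'$ for a $\Qq$-divisor $N'\sim_\Qq N|_{V'}$. For a divisor $w$ over $V'$ put $o(w):=\ell_w(\omega')+\ord_wN'$. By (L2), we have $o(v)=e\,o(w)$ whenever $\ord_v$ restricts to $e\cdot\ord_w$. So \eqref{eq: nd} also holds for divisors over $V'$.

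Since $K_{\Ff'}=K_{V'}-\dv(\omega')$, we get from \eqref{eq: cbf} and (L1) that
\begin{equation}\label{eq: subadj}
(K_\Ff+B+\Delta)|_{V'}\sim_\Qq K_{\Ff'}+\sum_w\big(o(w)+\epsilon(w)-c_w\big)w+M.
\end{equation}
We claim that the sum is effective. This is clear along a non-invariant $w$. Let $w$ be invariant, and let $v$ be a component of $f^*w$ of multiplicity $e$ which dominates $w$. Then $ec_w\leq1-\mult_v\Delta_S$, so it suffices to show that $1-\mult_v\Delta_S\leq o(v)$.

As $o(v)>0$, we may assume that $\mult_v\Delta_S<1$. Then $(Y,\Delta_Y)$ is plt at the generic point of $v$. There $Y$ has a cyclic quotient singularity of some order $m$, and $1-\mult_v\Delta_S\leq 1/m$. No exceptional divisor other than $S$ contains $v$, and $\ord_SN=0$. So $\pi^*N$ is integral near $v$ and $m\pi^*N$ is Cartier there. Thus $o(v)\in\frac1m\mathbb Z$, and $o(v)\geq1/m$ as required.

\medskip

\noindent\textbf{Step 3.} We compute $N$ on curves tangent to $\Ff'$.

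By \cite{Bir17}, $H|_V$ is not big. Let $\nu<d:=\dim V$ be its numerical dimension, and let $A$ be ample on $X$. The curve class $\gamma:=H^\nu A^{d-1-\nu}$ on $V'$ has non-zero image in $\NE(X)$, and $H\cdot\gamma=0$. So this image spans $R$, and \eqref{eq: subadj} gives $K_{\Ff'}\cdot\gamma<0$. In particular $\Ff'\neq0$. By foliated bend and break \cite[Corollary 2.28]{Spi20}, applied on a resolution, $V'$ is covered by $H$-trivial curves tangent to $\Ff'$.

Take a generically finite surjection $g\colon U\to V'$ from a smooth projective variety with a fibration $U\to T$ whose general fiber $C$ maps to such a curve. The foliation $g^{-1}\Ff'$ contains the fibers, so it is pulled back from $T$. Therefore $\dv(g^*\omega')\cdot C=0$, and no divisor on $U$ dominating $T$ is invariant. By (L1), (L2) and \eqref{eq: nd} over $V'$, such divisors have coefficient zero in $\dv(g^*\omega')+g^*N'$. Hence $g^*N'\cdot C=0$. The image of $C$ spans $R$, so $N\cdot R=0$.
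\end{proof}

\subsection{Construction of klt boundaries}

The descending induction in the next proof is modeled on B{\l}ocki's uniqueness argument for the Monge--Amp\`ere equation \cite{Blo03}.

\begin{prop}\label{prop: boundary}
Let $V\subset X$ be a closed subset all of whose components are tangent. Let $\pi\colon W\to X$ be a resolution and $G\geq0$ a $\Qq$-divisor on $W$ such that $\ord_EG\leq o(E)$ for every $E$. Let $A$ be an ample $\Qq$-divisor on $X$ such that
$$L:=\pi^*(N+A)-G$$
is big, with stable base locus contained in $\pi^{-1}(V)$. Then for every rational $\delta\in(0,1)$ there is a $\Qq$-divisor $\Delta\sim_\Qq N+A$ such that $\pi^*\Delta\geq G$ and $(X,B+(1-\delta)\Delta)$ is klt.
\end{prop}
\begin{proof}
We claim that every divisor $E_0$ over $X$ satisfies
\begin{equation}\label{eq: claim}
\sigma_{E_0}(L)+\ord_{E_0}G\leq o(E_0).
\end{equation}
To prove this we may assume that $E_0$ lies on $W$. Fix an ample divisor $Q$ on $W$, and let $k$ run through large factorials. Let $W_k\to W$ be a resolution on which $L=P_k+F_k$, where $kP_k$ is free and $kF_k$ is the fixed part of $|kL|$. We omit pullbacks from the notation. We may assume that $E_0$, $G$, $F_k$ and the exceptional locus over $X$ are supported on a reduced snc divisor $D_k$. Write
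$$F_k+G-O_{D_k}=\Psi_k-\Psi'_k,$$
where $\Psi_k$ and $\Psi_k'$ are effective and have no common component. Then
$$\Psi_k\leq F_k,\qquad P_k+\Psi_k-\Psi_k'=(N-O_{D_k})+A.$$
Each component $E$ of $\Psi_k$ lies over $V$, so it is invariant by Lemma \ref{lem: tangent}(1). The residue of \eqref{eq: logform} along $E$ is therefore a non-zero section of $\Oo_E(N-O_{D_k})$. Hence $(P_k+\Psi_k-\Psi'_k)|_E$ is pseudo-effective. For every product $\Omega$ of $n-2$ nef classes we get
\begin{equation}\label{eq: positive}
(P_k+\Psi_k)\cdot\Psi_k\cdot\Omega\geq\Psi_k'\cdot\Psi_k\cdot\Omega\geq0.
\end{equation}

Put $x_a:=P_k^a\cdot Q^{n-1-a}\cdot\Psi_k\geq0$. We show by descending induction on $a$ that $x_a\to0$ as $k\to\infty$. By Fujita approximation $P_k^n\to\vol(L)>0$. The orthogonality estimate (\cite[Theorem 4.1]{BDPP13}, \cite[Theorem 11.4.21]{Laz04}) says that $(P_k^{n-1}\cdot F_k)^2$ is at most a constant times $\vol(L)-P_k^n$. So $x_{n-1}\to0$.

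Suppose that $x_{a+1}\to0$, and set $(\alpha,\beta):=\alpha\cdot\beta\cdot P_k^a\cdot Q^{n-2-a}$. The Khovanskii--Teissier inequalities give $(P_k,P_k)\geq c>0$ with $c$ independent of $k$. The numbers $(P_k,Q)$ are bounded, since $mQ-P_k$ is pseudo-effective for a fixed $m$. By the Hodge index theorem, the form
$$q(\alpha,\beta):=\frac{(\alpha,P_k)(\beta,P_k)}{(P_k,P_k)}-(\alpha,\beta)$$
is positive semi-definite. The numbers $q(Q,Q)$ are bounded, and \eqref{eq: positive} gives
$$q(\Psi_k,\Psi_k)\leq x_{a+1}^2/c+x_{a+1}\longrightarrow0.$$
By Cauchy--Schwarz, $q(Q,\Psi_k)\to0$. Hence $x_a=(Q,\Psi_k)\to0$, which completes the induction.

Now $x_0\geq(\mult_{E_0}\Psi_k)\,Q^{n-1}\cdot E_0$, so $\mult_{E_0}\Psi_k\to0$. As $\mult_{E_0}F_k\to\sigma_{E_0}(L)$, this proves \eqref{eq: claim}.

For $k$ divisible enough, let $\mathfrak a_k\subset\Oo_X$ be the base ideal of the subsystem $\pi_*(|kL|+kG)$ of $|k(N+A)|$. These ideals form a graded sequence. By \eqref{eq: claim} and \eqref{eq: ld}, we have $\ord_E(\mathfrak a_\bullet)\leq o(E)\leq\ld(E,X,B)$ for every $E$. The valuative formula for the lc threshold of a graded sequence (see \cite{JM12,BJ20} and, for pairs, \cite[Chapter 1]{Xu25}) gives
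$$\lim_{k\to\infty}k\cdot\lct(X,B;\mathfrak a_k)=\inf_E\frac{\ld(E,X,B)}{\ord_E(\mathfrak a_\bullet)}\geq1.$$
So we may take for $k\Delta$ a general member of this subsystem, with $k$ large.
\end{proof}

\begin{thm}\label{thm: step}
Let $R$ be a $(K_\Ff+B)$-negative ray cut out by a nef and big $\Rr$-divisor $H$. Then there is a $\Qq$-divisor $\Delta\geq0$ such that $(X,B+\Delta)$ is klt and $(K_X+B+\Delta)\cdot R<0$. The divisorial contraction or flip of $R$ exists, and it leads to an admissible triple.
\end{thm}
\begin{proof}
If $N\cdot R\geq0$, take $\Delta=0$. Otherwise all components of $\Bp(H)$ are tangent, by Lemma \ref{lem: transverse}. Let $A_0$ be a small ample divisor, let $m\gg0$, and let $A$ be a $\Qq$-divisor close to $mH+A_0$. Then $A$ is ample and $(K_\Ff+B+A)\cdot R<0$. Since $(N+A)/m$ is close to $H$, the divisor $N+A$ is big and its stable base locus lies in $\Bp(H)$. Proposition \ref{prop: boundary} with $G=0$ gives a klt pair $(X,B+\Delta)$ with $\Delta\sim_\Qq(1-\delta)(N+A)$. For small $\delta$ we have $(K_X+B+\Delta)\cdot R<0$.

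So $R$ has a contraction, which is birational because $H$ is big. If it is small, its flip exists by \cite{BCHM10}. In both cases the new pair $(X^+,B^+)$ is $\Qq$-factorial klt. The step is $(K_\Ff+B)$-negative, so $(\Ff^+,B^+)$ is lc by the negativity lemma.

It remains to see that $o(E)$ does not change when $E$ is not invariant. If $N\cdot R=0$, then $N$ and $N^+$ have the same pullback to a common resolution, so no $o(E)$ changes. If $N\cdot R\neq0$, then the exceptional locus lies in $\Bp(H)$ and is tangent by Lemmas \ref{lem: transverse} and \ref{lem: tangent}(1). So it does not contain the center of $E$.
\end{proof}

\begin{lem}\label{lem: extract}
Let $E$ be an lc place of $(\Ff,B)$. Then $E$ is invariant, and there is a projective birational morphism $Y\to X$ from a $\Qq$-factorial klt variety whose only exceptional divisor is $E$.
\end{lem}
\begin{proof}
We have $o(E)=\ld(E,X,B)>0$, so $E$ is invariant and its center $V$ is tangent. Let $\pi\colon W\to X$ be a log resolution whose exceptional divisor $D$ contains $E$, and put $G:=o(E)E$. A logarithmic form has non-negative logarithmic order along every divisor. So \eqref{eq: logform} gives $o(E')\geq\ord_{E'}O_D\geq\ord_{E'}G$ for all $E'$. If $A$ is sufficiently ample, then $\pi^*(N+A)-G$ is big and its stable base locus lies over $V$. Proposition \ref{prop: boundary} gives a klt pair on $X$ for which $E$ has log discrepancy at most $\delta\,o(E)$. We take $\delta$ small and apply \cite[Corollary 1.4.3]{BCHM10}.
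\end{proof}

\subsection{The MMP with scaling}

\begin{cons}\label{cons: mmp}
Assume that $K:=K_\Ff+B$ is pseudo-effective. Only countably many models $X'$ can be reached from $X$ by steps as in Theorem \ref{thm: step}, since each ray is spanned by a curve. The boundary of a convex cone has a unique supporting hyperplane at almost every point. So almost every class $A\in N^1(X)_\Rr$ has the following property: for every such $X'$ and every $t>0$, if the image of $K+tA$ on $X'$ is nef but not ample, then it cuts out a single ray. Fix such an $A$ for which $A$ and $K+A$ are ample.

Put $X_0:=X$ and $t_0:=1$. A subscript $i$ denotes the image on $X_i$. Suppose that $(X_i,\Ff_i,B_i)$ is admissible and that $K_i+tA_i$ is ample for $t$ slightly smaller than $t_i$. If $K_i$ is nef, we stop. Otherwise, let $t_{i+1}\in(0,t_i)$ be the smallest number such that $H_i:=K_i+t_{i+1}A_i$ is nef. Then $H_i$ is big, and it cuts out a ray $R_i$ with
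$$K_i\cdot R_i<0<A_i\cdot R_i.$$
Let $X_i\dashrightarrow X_{i+1}$ be the step given by Theorem \ref{thm: step}, and let $T_i$ be the target of the contraction of $R_i$. By the base-point-free theorem, $H_i$ is the pullback of an ample class on $T_i$. As $K_{i+1}$ is ample over $T_i$, the divisor $K_{i+1}+tA_{i+1}$ is ample for $t$ slightly smaller than $t_{i+1}$, and we can continue.

This is the $K$-MMP with scaling of $A$. The numbers $t_i$ strictly decrease, and $K_i+tA_i$ is nef for $t\in[t_{i+1},t_i]$.
\end{cons}

\section{Termination}

\subsection{Adjunction to an lc place}

Let $E$ be an invariant divisor over $X$, with uniformizer $y$. Rescale $\omega$ so that $\omega=dy/y+\beta$ with $\beta$ regular at the generic point of $E$, and put $\eta:=\beta|_E$. Taking the residue of $\omega\wedge d\omega=0$ shows that $\eta$ is closed. Up to sign, it is the connection form of the Bott connection on the normal bundle of $E$. For a divisor $w$ over $E$ we define
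$$\irr(w):=\max\{0,-\ell_w(\eta)\}.$$
A change of $y$ adds to $\eta$ the logarithmic derivative of a rational function. So $\irr(w)$ depends only on $\Ff$, $E$ and $w$. Let $\Irr$ be the $\mathbf b$-divisor on $E$ with coefficients $\irr(w)$. It is the rank one case of the irregularity $\mathbf b$-divisor studied by Kedlaya \cite{Ked21}.

\begin{lem}\label{lem: irr}
$\Irr$ descends to a nef Cartier divisor on some smooth projective model of $E$.
\end{lem}
\begin{proof}
Take a smooth projective model on which the poles of $\eta$ have normal crossings. Analytically locally we have $\eta=\sum\lambda_j\,dx_j/x_j+dg$, where $\lambda_j\in\mathbb C$ and $g$ is a meromorphic function, unique up to adding a holomorphic one. If $\ord_wg<0$, then $\ell_w(dg)=\ord_wg$. Otherwise $\ell_w(dg)\geq0$. Hence $\irr(w)=\max\{0,-\ord_wg\}$.

The fractional ideals $\Oo+\Oo g$ glue to a coherent fractional ideal, which is algebraic by GAGA. On a resolution it becomes $\Oo(I)$ for a Cartier divisor $I\geq0$, and $\Irr$ descends to $I$. Near $\Supp I$ the functions $g$ generate $\Oo(I)$, and any two of them differ by a holomorphic function. So they define a nowhere vanishing section of $\Oo(I)/\Oo=\Oo_I(I)$. Thus $I$ is effective and trivial on its support, hence nef.
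\end{proof}

\begin{prop}\label{prop: adjunction}
Let $(X,\Ff,B)$ be admissible, let $E$ be an lc place of $(\Ff,B)$, and let $\pi\colon Y\to X$ be as in Lemma \ref{lem: extract}. Let $V$ be the normalization of $E\subset Y$ and $\nu\colon V\to X$ the induced morphism. Then there is an lc generalized pair $(V,B_V,\Irr)$ with the following properties.
\begin{enumerate}
\item $K_V+B_V+\Irr_V\sim_\Qq\nu^*(K_\Ff+B)$.
\item The log discrepancy of a divisor $w$ over $V$ is $\ld(E_{w,k},\Ff,B)$ for $k\gg0$.
\item Let $D\geq0$ be an $\Rr$-divisor on $X$ whose support does not contain $\nu(V)$. Let $d_j$ be the coefficients of $B$ and of $D$. Then every coefficient of $B_V+\nu^*D$ has the form
$$1-\frac1m+\frac{l_0+\sum_j l_jd_j}{m}$$
with integers $m\geq1$ and $l_0,l_j\geq0$.
\end{enumerate}
\end{prop}
\begin{proof}
Normalize $\omega$ as above. Let $K_X=\dv(\theta)$, where $\theta$ is a rational $n$-form with a simple pole along $E$, and let $K:=K_X+N+B$. As $E$ is an lc place, $\ord_EK=0$, so $\pi^*K$ restricts to a divisor $K|_V$. Put $K_V:=\dv(\Res_E\theta)$ and define $B_V:=K|_V-K_V-\Irr_V$. This gives (1). By \eqref{eq: ld}, \eqref{eq: flag} and Lemma \ref{lem: flag}(2), for $k\gg0$ we have
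\begin{equation}\label{eq: adj}
\ld(E_{w,k},\Ff,B)=1+\ord_w(\Res_E\theta)+\irr(w)-\ord_w(K|_V).
\end{equation}
This proves (2), and shows that all log discrepancies are non-negative. It remains to prove (3), which also shows that $B_V\geq0$.

Let $w$ be a prime divisor on $V$. Its image has codimension two in $Y$. Let $Y'$ be the local cover of $Y$ there, and let $E'$ be a component of the preimage of $E$. Let $w'$ be a divisor above $w$ on the normalization of $E'$, with ramification index $m$. We have $\pi^*K=K_{\Ff_Y}+\pi_*^{-1}B$ and $\pi^*D=\pi_*^{-1}D$. Prime divisors of $Y$ become Cartier on $Y'$, so $\pi^{-1}_*B$ and $\pi^{-1}_*D$ contribute $\frac1m\sum l_jd_j$ to the coefficient of $w$.

Let $a$ be the right-hand side of \eqref{eq: adj} with $K_{\Ff_Y}$ in place of $K$. We must show that $ma=1-l_0$ for an integer $l_0\geq0$. Logarithmic orders multiply by the ramification index, so $ma$ is the same expression computed on $Y'$ at $w'$.

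The foliation on $Y'$ is reflexive, hence free in codimension two. Let $\xi_1,\dots,\xi_{n-1}$ be a local basis. These vector fields are tangent to $E'$, and they lift to its normalization by Seidenberg's theorem \cite{Sei66}. Let $r\geq0$ be the order along $w'$ of the wedge product of the lifts. Evaluating $\Res_E\theta$ on this wedge product gives
$$ma=1+\irr(w')-r.$$
We may compute $\eta$ with a local equation $y$ of $E'$ in $Y'$. Then the functions $\eta(\xi_j)=-(\xi_j(y)/y)|_{E'}$ are regular. By Cramer's rule, $\eta$ has a pole of order at most $r$ along $w'$. So $l_0:=r-\irr(w')$ is a non-negative integer.
\end{proof}

\subsection{Special termination}

We adapt Shokurov's special termination (see \cite{Fuj07}). The separatrices of $\Ff$ need not be algebraic, so we work with varieties which map to $X$ and need not lie in it.

\begin{setup}\label{setup}
Assume that the MMP of Construction \ref{cons: mmp} is infinite. Its steps are flips for $i\gg0$, and we denote the flipping locus by $Z_i\subset X_i$. Put
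$$\tau:=\lim t_i,\qquad s_i:=t_i-\tau,\qquad L_i:=K_i+\tau A_i.$$
On a common resolution of $X_i$ and $X_{i+1}$, let $\Phi_i$ be the pullback of $A_{i+1}$ minus the pullback of $A_i$. Omitting pullbacks, we have
\begin{equation}\label{eq: wall}
(L_i+sA_i)-(L_{i+1}+sA_{i+1})=(s_{i+1}-s)\Phi_i\qquad\text{for all }s\in\Rr.
\end{equation}
By the negativity lemma \cite[Lemma 3.39]{KM98}, $\Phi_i\geq0$, and for a flip $\Supp\Phi_i$ is the whole preimage of $Z_i$.
\end{setup}

\begin{defn}\label{defn: stratum}
In Set-up \ref{setup}, fix an effective representative of $A$. A \emph{stratum} is a sequence of projective generalized pairs $(V_i,\Delta_i,\Mm)$, $i\gg0$, with morphisms $\nu_i\colon V_i\to X_i$, subject to the following conditions.
\begin{enumerate}
\item The $V_i$ have the same function field, and $\Mm$ is a fixed $\mathbf b$-divisor which descends to a nef Cartier divisor on some model.
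\item $\nu_i(V_i)\not\subset Z_i\cup\Supp A_i$, and the $\nu_i$ commute with the flips.
\item The coefficients of the $\Delta_i\geq0$ lie in a fixed DCC set.
\item $K_{V_i}+\Delta_i+\Mm_{V_i}\sim_\Rr\nu_i^*L_i$, and $(V_i,\Delta_i+s_i\nu_i^*A_i,\Mm)$ is lc.
\item The log discrepancies $a_i(w)$ of $(V_i,\Delta_i,\Mm)$ satisfy
$$a_{i+1}(w)-a_i(w)=s_{i+1}\ord_w\Phi_i.$$
\end{enumerate}
In (5), $\Phi_i$ is pulled back to a high model of $V_i$. Thus $\ord_w\Phi_i\geq0$, with strict inequality exactly when the center of $w$ on $X_i$ lies in $Z_i$.
\end{defn}

\begin{prop}\label{prop: special}
For every stratum, $\nu_i(V_i)\cap Z_i=\emptyset$ for $i\gg0$.
\end{prop}
\begin{proof}
We use induction on $\dim V_i$. In dimension zero the claim is condition (2).

\medskip

\noindent\textbf{Step 1.} Let $\Xi_i\subset X_i$ be the image of the non-klt locus of $(V_i,\Delta_i,\Mm)$. We show that $\Xi_i\cap Z_i=\emptyset$ for $i\gg0$.

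By (5), the divisors with $a_{i+1}=0$ are those with $a_i=0$ whose center on $X_i$ does not lie in $Z_i$. The divisors with $a_i=0$ have finitely many centers on $X_i$, and the number of these centers drops whenever one of them lies in $Z_i$. So for $i\gg0$ none of them lies in $Z_i$, and the set of divisors with $a_i=0$ does not depend on $i$.

For each of these centers choose a divisor $S$ with this center and with $a_i(S)=0$. Take a dlt modification of $(V_i,\Delta_i,\Mm)$ on which $S$ appears \cite[Lemma 4.5]{BZ16}, and apply adjunction to $S$. The resulting generalized pairs form a stratum. Indeed, (4) forces $\ord_S\nu_i^*A_i=0$, which gives (2). Condition (3) is \cite[Proposition 4.9]{BZ16}. Conditions (1), (4) and (5) follow by restricting to $S$ on a common log resolution. The induction hypothesis proves our claim.

Fix $j$ such that $\Xi_i\cap Z_i=\emptyset$ for all $i\geq j$. Then $X_j\dashrightarrow X_i$ is an isomorphism near $\Xi_j$ for all $i\geq j$.

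\medskip

\noindent\textbf{Step 2.} We show that, after increasing $j$,
\begin{equation}\label{eq: stable}
a_i(w)=a_j(w)\quad\text{for all $i\geq j$ and all prime divisors $w$ on $V_i$.}
\end{equation}

Let $\mathcal W$ be the set of divisors $w$ for which \eqref{eq: stable} fails for some $i$. For such $w$ and $i$ we have $a_j(w)<a_i(w)\leq1$, and the center of $w$ on $X_j$ does not lie in $\Xi_j$. So the center of $w$ on $V_j$ meets the klt locus. A klt generalized pair has only finitely many divisors of log discrepancy less than one. Hence $\mathcal W$ is finite.

If $w\in\mathcal W$ appears on infinitely many $V_i$, then its coefficients $1-a_i(w)$ on them form a non-increasing sequence in a DCC set. So $a_i(w)$ is eventually constant. Any other $w\in\mathcal W$ eventually stops appearing. Increasing $j$, we obtain \eqref{eq: stable}.

\medskip

\noindent\textbf{Step 3.} Let $i\geq j$ and $s\in[s_{i+1},s_i]$. By \eqref{eq: wall}, on a high model of $V_j$ we have
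$$\nu_j^*(L_j+sA_j)\sim_\Rr\nu_i^*(L_i+sA_i)+\sum_{j\leq k<i}(s_{k+1}-s)\Phi_k.$$
The first term on the right is nef and comes from $V_i$. The second is effective, and it is exceptional over $V_i$ by (5) and \eqref{eq: stable}. So this is the Nakayama--Zariski decomposition. For every $w$ and every $s\in(0,s_j]$ we obtain
\begin{equation}\label{eq: sigma}
\sigma_w\big(\nu_j^*(L_j+sA_j)\big)=\sum_{k\geq j}\max\{s_{k+1}-s,0\}\cdot\ord_w\Phi_k.
\end{equation}
Letting $s\to0$, we also see that $\nu_j^*L_j$ is pseudo-effective.

By (4) and Lemma \ref{lem: affine}, there is $s_*>0$ such that \eqref{eq: sigma} is affine on $(0,s_*]$ for every $w$. Hence $\ord_w\Phi_k=0$ for all $w$ as soon as $s_{k+1}<s_*$. Since $\Supp\Phi_k$ is the whole preimage of $Z_k$, this means that $\nu_k(V_k)\cap Z_k=\emptyset$.
\end{proof}

\begin{cor}\label{cor: special}
In Set-up \ref{setup}, let $E$ be an lc place of $(\Ff_i,B_i)$ for all $i\gg0$. Then the center of $E$ on $X_i$ is disjoint from $Z_i$ for $i\gg0$.
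\end{cor}
\begin{proof}
A step of the MMP strictly increases the log discrepancy of every divisor centered in its exceptional locus. So $E$ is an lc place for all $i\geq0$, and each step is an isomorphism at the generic point of its center. Let $\nu_i\colon(V_i,B_{V_i},\Irr)\to X_i$ be given by Proposition \ref{prop: adjunction}. The nef part $\Irr$ does not depend on $i$.

Represent $A$ by a combination of general very ample divisors with coefficients in $(0,1)$. By Bertini's theorem, $(V_0,B_{V_0}+\nu_0^*A,\Irr)$ is lc. Put $\Delta_i:=B_{V_i}+\tau\nu_i^*A_i$. We check that the $(V_i,\Delta_i,\Irr)$ form a stratum. Conditions (1) and (2) are clear. Condition (5) follows from Proposition \ref{prop: adjunction}(2), \eqref{eq: flag} and \eqref{eq: wall}. The same formulas show that the log discrepancies of $(V_i,B_{V_i}+t_i\nu_i^*A_i,\Irr)$ are at least those of $(V_0,B_{V_0}+t_i\nu_0^*A,\Irr)$, which gives (4). Condition (3) follows from Proposition \ref{prop: adjunction}(3). We conclude by Proposition \ref{prop: special}.
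\end{proof}

\subsection{Flips away from the singular locus}

Let $(X,\Ff,B)$ be admissible. A subvariety $\Theta\subset X$ of codimension two is a \emph{singular component} of $\Ff$ if the foliation induced on the local cover at the generic point of $\Theta$ is singular along the preimage of $\Theta$. There are finitely many of them, since each is a component of the singular locus of $X$ or of $\Ff|_{X_{\rm reg}}$, or the closure of one.

\begin{lem}\label{lem: component}
Every singular component of $\Ff$ is the center of an lc place of $(\Ff,B)$.
\end{lem}
\begin{proof}
On the local cover, let $\omega'$ generate the conormal sheaf, let $\Theta'$ be the preimage of the component, and let $E'$ be the exceptional divisor of its blow-up. Near a general point of $\Theta'=\{x=y=0\}$ write $\omega'=a\,dx+b\,dy+\sum c_j\,dz_j$. All coefficients lie in the ideal $(x,y)$. If $d\omega'$ vanishes along $\Theta'$, then $c_j\in(x,y)^2$. If it does not, then by Kupka's theorem \cite{Kup64} we may choose the coordinates so that $c_j=0$. In both cases $\ell_{E'}(\omega')\geq2$.

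By \eqref{eq: ld}, the foliated log discrepancy of $E'$ is at most $0$. It is a positive multiple of $\ld(E,\Ff,B)$, where $E$ is the divisor over $X$ below $E'$. As $(\Ff,B)$ is lc, $E$ is an lc place.
\end{proof}

The next lemma is a relative form of Bott's vanishing theorem. For other versions on singular varieties see \cite{Dru21,CS26b}.

\begin{lem}\label{lem: bott}
Let $f\colon X\to T$ be a birational contraction such that $-(K_\Ff+B)$ is $f$-ample. Let $C$ be a curve in a fiber of $f$ which meets no singular component of $\Ff$. Then $N\cdot C=0$.
\end{lem}
\begin{proof}
Shrinking $T$ around the image of this fiber, we may assume that $T$ is affine and that $\Ff$ has no singular component. Multiplication by $\omega$ identifies $\Oo_X(-N)$ with the conormal sheaf of $\Ff$. Choose $m>0$ such that $mN$ is Cartier, and local equations $h_\alpha$ of $-mN$ on affine open sets $U_\alpha$ which cover $X$. By integrability, $d\omega=\vartheta\wedge\omega$ for some rational $1$-form $\vartheta$, unique up to multiples of $\omega$. Let $\mathcal T$ be the sheaf of rational functions $g$ for which the forms
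$$\vartheta_\alpha:=\vartheta+g\omega-\frac1m\frac{dh_\alpha}{h_\alpha}$$
are regular in codimension one on $U_\alpha$. Where $\mathcal T$ has local sections, it is a torsor under $\Oo_X(-N)$.

We first show that $\mathcal T$ has local sections at every point of codimension at most two. On the local cover we have $\omega=h\omega'$, where $\omega'$ is regular and nowhere zero, and $h^m/h_\alpha$ is a unit. Contracting $\omega'\wedge d\omega'=0$ with a vector field on which $\omega'$ is $1$, we get $d\omega'=\vartheta'\wedge\omega'$ with $\vartheta'$ regular. So $\vartheta+g\omega=dh/h+\vartheta'$ for some $g$. Averaging $g$ over the group gives an \'etale local section of $\mathcal T$. A torsor under a coherent sheaf which is \'etale locally trivial is Zariski locally trivial.

Thus $\mathcal T$ is a torsor outside a closed set $\Sigma$ of codimension at least three. The sheaf $\Oo_X(-N)$ is Cohen--Macaulay by \cite[Corollary 5.25]{KM98}, so $H^1(U_\alpha\setminus\Sigma,\Oo_X(-N))=0$. Hence $\mathcal T$ has a section on $U_\alpha\setminus\Sigma$. This is a section on $U_\alpha$, because $\mathcal T$ is defined by a condition in codimension one. So $\mathcal T$ is a torsor on all of $X$.

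The divisor $-N-(K_X+B)=-(K_\Ff+B)$ is $f$-ample. By Kawamata--Viehweg vanishing, $H^1(X,\Oo_X(-N))=0$, so $\mathcal T$ has a global section. The corresponding forms $\vartheta_\alpha$ are reflexive, and they become regular on a resolution of $X$. There the forms $m\vartheta_\alpha$ define a regular connection on the pullback of $\Oo_X(mN)$. A line bundle with a regular connection has degree zero on every complete curve.
\end{proof}

\begin{thm}\label{thm: eventually}
In Set-up \ref{setup}, we have $N_i\cdot R_i=0$ for $i\gg0$.
\end{thm}
\begin{proof}
The center of an lc place does not lie in a flipped locus. So by Lemma \ref{lem: component}, for $i\gg 0$ every singular component of $\Ff_{i+1}$ is the birational transform of a singular component of $\Ff_i$ which does not lie in $Z_i$. The number of singular components is therefore eventually constant, and from then on none of them lies in $Z_i$. An lc place centered on one of them remains an lc place at all later steps. By Corollary \ref{cor: special}, $Z_i$ is disjoint from all singular components for $i\gg0$. Now Lemma \ref{lem: bott} applies.
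\end{proof}

\subsection{Termination in the big case}

The following statement is also a consequence of Hashizume's termination theorem for klt pairs with big boundary \cite{Has26}. With scaling there is a short direct proof. Its first paragraph is the argument of \cite[Lemma 3.19]{HQZ25}.

\begin{prop}\label{prop: big}
If $D:=K_X+B+tN$ is big for some $t\in\Rr$, then the MMP of Construction \ref{cons: mmp} terminates.
\end{prop}
\begin{proof}
Suppose that it does not. We may assume that $t$ is rational. By Theorem \ref{thm: eventually}, there is $j$ such that for $i\geq j$ the steps are flips and
$$D_i\cdot R_i=(K_{X_i}+B_i)\cdot R_i<0.$$
Choose $\alpha>0$ such that $(X_j,B_j+\alpha G)$ is lc for every effective $G\sim_\Qq D_j$. The flips are negative for all of these pairs, so $(X_i,B_i+\alpha G)$ is lc for every $i\geq j$ and every effective $G\sim_\Qq D_i$. Let $v$ be a valuation with log discrepancy $\ld(v)$, centered at a closed point $x\in X_i$. A non-zero section of $kD_i$ vanishes along $v$ to order at most $k\ld(v)/\alpha$. Counting sections gives $\ld(v)^n\vol(v)\geq\alpha^n\vol(D_j)$. So the local volume of $(X_i,B_i)$ at $x$ is at least $\alpha^n\vol(D_j)$. By \cite[Corollary 1.4]{XZ21}, the Cartier index at $x$ of a $\Qq$-Cartier Weil divisor is at most $n^n$ divided by the local volume. Hence there is $I>0$ such that $I$ times any Weil divisor on any $X_i$, $i\geq j$, is Cartier.

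Let $C_i$ be a curve of minimal degree in $R_i$. Let $P$ be a prime divisor on $X_j$, and write $D_j\sim_\Qq\delta P+P'$ with $\delta>0$ and $P'\geq0$. The pairs $(X_i,B_i+\alpha\delta P_i)$ and $(X_i,B_i+\alpha P'_i)$ are lc. The bound on the length of extremal rays gives
$$\delta P_i\cdot C_i\geq-2n/\alpha,\qquad P_i'\cdot C_i\geq-2n/\alpha.$$
The sum of the two left-hand sides is $D_i\cdot C_i<0$. So the numbers $P_i\cdot C_i\in\frac1I\mathbb Z$ are bounded, and they take finitely many values.

Finitely many prime divisors span $N^1(X_j)_\Rr\cong N^1(X_i)_\Rr$. Hence the curves $C_i$ define only finitely many linear forms on this space. Then $t_{i+1}=-(K_i\cdot C_i)/(A_i\cdot C_i)$ takes finitely many values. This is impossible, since the $t_i$ strictly decrease.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm: reduction}]
The MMP is given by Construction \ref{cons: mmp}, and its triples are admissible by Theorem \ref{thm: step}. If it is finite, it ends with $K_{\Ff_i}+B_i$ nef. If it is infinite, then Theorem \ref{thm: eventually} gives $(K_{X_i}+B_i)\cdot R_i=(K_{\Ff_i}+B_i)\cdot R_i<0$ for $i\gg0$. So its tail is an infinite sequence of flips of klt pairs.
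\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: termination}]
We have $tK_\Ff+(1-t)K_X+B=K_X+B+tN$, so (1) is Proposition \ref{prop: big}. For the three special cases take $t=1$, $t=0$ and $t=2$ respectively. Part (2) follows from Theorem \ref{thm: reduction} and the termination of flips for projective klt pairs with rational boundary in dimension at most four. This is classical in dimension three, and it is proved in \cite{Ope26b} in dimension four.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: simple}]
The triple $(X,\Ff,0)$ is admissible by Example \ref{ex: simple}. Apply Theorem \ref{thm: termination}(1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: zariski}]
Let $(X',\Ff',B')$ be the minimal model, and let $p\colon W\to X$ and $q\colon W\to X'$ be a common resolution. Then $p^*(K_\Ff+B)=q^*(K_{\Ff'}+B')+F$, where $F\geq0$ is a $q$-exceptional $\Qq$-divisor. This is the Zariski decomposition, and $\vol(K_\Ff+B)=(K_{\Ff'}+B')^n$ is rational.
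\end{proof}

\end{document}
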